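# Asymptotic Existence of Affine Designs and Homogeneous Generalized Hadamard Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generalized Hadamard codes over $\mathbb F_q$ that are closed under multiplication by scalars are studied. They are equivalent to affine resolvable designs with $q$ blocks in each parallel class. Let $q>2$ be a power of a prime $p$, and let $k$ be prime to $p$. It is proven that, for all large $t$, such a code of length $v=kp^t$ exists if and only if $q-1$ divides $v-1$ and, when $q$ is odd, $vq^{(v-1)/(q-1)}$ is a square. Thus the necessary conditions of Bose and Shrikhande are asymptotically sufficient for every prime power $q>2$.

## I. Introduction

Let $F=\mathbb F_q$, where $q=p^e$ and $p$ is prime, and put $\nu=q-1$. A *generalized Hadamard* (GH) *matrix* of order $v$ is a $v\times v$ matrix $H$ over $F$ in which the difference of two distinct rows contains each element equally often. Assume that the first row and column are zero. As in [5], let $F_H$ be the set of rows and $C_H=F_H+F\mathbf 1$ the *GH code*. We call $H$ and $C_H$ *homogeneous* if $aF_H=F_H$ for all $a\in F^*$. Linear GH codes are homogeneous, and their lengths are powers of $q$.

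An *affine design* $\mathrm{AD}(q,v)$ consists of $r=(v-1)/\nu$ partitions of a $v$-set into $q$ blocks of size $v/q$, such that blocks from different partitions meet in $v/q^2$ points. These are the affine resolvable $2$-designs with $q$ blocks in a parallel class [1], [2].

**Lemma I.1.** An $\mathrm{AD}(q,v)$ exists if and only if there is a homogeneous GH matrix of order $v$.

*Proof.* Label the blocks of the $i$th partition by $F$, giving label $0$ to the block through a fixed point. This defines a function $f_i$, and $0$ and the functions $af_i$ are the rows of a homogeneous GH matrix. Conversely, choose a row $f_i$ from each nonzero $F^*$-orbit. For $i\ne j$, every nontrivial combination of $f_i$ and $f_j$ is equidistributed. Hence so is the pair $(f_i,f_j)$. ∎

Let $\mathbb C_0^\Omega$ be the space of functions on $\Omega$ with sum zero. Let $A=\{z\in\mathbb Z^F:\sum z_g=0\}$, a lattice of rank $\nu$ and determinant $q$. Given disjoint $n$-sets $B_g\subset\Omega$, $g\in F$, the space $\{\sum z_g\mathbf 1_{B_g}:z\in\mathbb C_0^F\}$ is a *tile* of *size* $n$ with *support* $\bigcup B_g$. An $\mathrm{AD}(q,v)$ is the same as an orthogonal decomposition of $\mathbb C_0^v$ into tiles of full support.

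We call $v$ *admissible* if $r=(v-1)/\nu$ is an integer and, when $q$ is odd, $vq^r$ is a square.

**Proposition I.2** ([2], [13]). If an $\mathrm{AD}(q,v)$ exists, then $v$ is admissible.

*Proof.* Over $\mathbb Q$, the zero-sum space has determinant $v$ modulo squares, and each of the $r$ tiles has determinant $(v/q)^\nu q$. For $q$ odd, $\nu$ is even. ∎

The affine designs recorded in [1], [14] have $q=2$ or have $v$ equal to a power of $q$. It has been conjectured that there are no other parameters [14]. For $q=2$ the objects are Hadamard matrices, and Seberry [12] proved that the order $k2^t$ occurs for every $k$ and all large $t$. De Launey and Dawson [3] constructed GH matrices from Hadamard matrices over large fields, without homogeneity. In [5], ranks and kernels of GH codes were studied, and the existence results for lengths other than powers of $q$ assume a starting matrix.

In this paper, we determine the asymptotic spectrum for every $q>2$.

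**Theorem I.3.** Let $q=p^e>2$ and let $k$ be prime to $p$. There is a $t_0$ such that, for $t\ge t_0$, an $\mathrm{AD}(q,kp^t)$ exists if and only if $kp^t$ is admissible.

The paper is organized as follows. In Section II, we turn tiles of small support into designs. In Section III, we introduce stable subspaces, which can be tiled after enlarging the point set. In Section IV, we show that a congruence modulo $\nu$ makes an integral simplex stable. In Section V, we construct a complete system of such simplices by strong approximation. Section VI contains the proof of the theorem, and Section VII gives some conclusions.

## II. Kronecker sums and tilings

From now on $q>2$, and $k$ is the part prime to $p$ of an admissible number. Thus $k$ is odd and prime to $\nu$, and it is a square if $p$ is odd. Put $\mathcal N=\{kp^j:j\ge0\}$. A subspace is *tiled* if it is an orthogonal sum of tiles with sizes in $\mathcal N$. All direct sums below are orthogonal.

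A weighing matrix $W(n,N)$ is an $n\times n$ matrix with entries $0,\pm1$ and $WW^T=NI$. For fixed $N$, it exists for all large powers $n$ of $2$ [6]. If $N$ is a square, it exists for all large $n$ [7]. In particular, $W(n,k)$ exists for some power $n$ of $q$.

Fix a nontrivial additive character $\chi$ of $F$. The letters $E,V,Z$ denote finite $F$-spaces with a nondegenerate dot product. For $0\neq\xi\in V$, the functions $\chi(a\xi\cdot y)$, $a\in F^*$, span a tile $T_\xi$ of full support. The space $\mathbb C_0^V$ is the sum of the $T_\xi$, one for each line $F\xi$.

A *twisted vector* $b$ on $\Omega$ has *coefficients* $c\in\mathbb Z^\Omega$ and *phases* $\varphi\in F^\Omega$. Put
$$b^a(x)=c_x\chi(a\varphi_x),\qquad |b|^2=|c|^2,\qquad \langle b\rangle=\operatorname{span}\{b^a(x)\chi(a\gamma):a\in F^*\}\subset\mathbb C^{\Omega\times F}.$$
Integer vectors are regarded as twisted vectors with zero phases. Changing the phases only permutes the points of $\Omega\times F$. If all coefficients are $0$ or $1$, we call $b$ *plain*; then $\langle b\rangle$ is a tile of size $|b|^2$. Twisted vectors $b_j$ form a *basis* if the $b_j^a$ form an orthogonal basis of $\mathbb C^\Omega$ for every $a\ne0$.

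We write $b+D$ for the result of adding $D\in F^\Omega$ to the phases. We write $b[\xi]$ for the twisted vector on $\Omega\times V$ with coefficients $c_x$ and phases $\varphi_x+\xi\cdot y$. Up to a permutation of points, $\langle b[\xi]\rangle=\langle b\rangle\otimes\mathbf 1_V$. For any choice of a basis $(b_{\xi j})_j$ for each $\xi\in V$,
$$\mathbb C^{\Omega\times V}\otimes\mathbb C_0^F=\bigoplus_{\xi,j}\langle b_{\xi j}[\xi]\rangle .$$

The following operation is a form of the Kronecker sum. For each power $m\ge q$ of $p$, projecting the multiplication table of $\mathbb F_m$ additively onto $F$ gives a GH matrix $(h_{ij})$. Take $m$ tiles of size $n$ with disjoint supports. For each $i$, add $h_{ij}$ to the block labels of the $j$th tile and unite the blocks with equal labels. We obtain $m$ orthogonal tiles of size $mn$ with the same span. We call this *merging*. It also applies to plain vectors.

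The next lemma removes signs by means of Gauss sums, an idea that comes from [3].

**Lemma II.1.** Let $b$ have coefficients $c_x\in\{0,\pm1,\pm q^J\}$. Let $h$ be a quadratic form on $V$, and let $D_x$, $x\in\Omega$, be polynomials of degree at most $2$ on $V$. Whenever $c_x\neq0$, suppose that the quadratic part of $D_x+h$ vanishes on its radical and has rank $2d+2\log_q|c_x|$. Suppose also that it is hyperbolic if $c_x>0$ and elliptic if $c_x<0$. Then $\bigoplus_{\xi\in V}\langle(b+D(\xi))[\xi]\rangle$ is a direct sum of spaces $\langle b'\rangle$ with $b'$ plain and $|b'|^2=q^{2d}|b|^2$.

*Proof.* For each $a\ne0$, change to the orthogonal basis
$$\sum_{\xi}\chi\big(a(h(\xi)-\xi\cdot y_0)\big)\,(b+D(\xi))[\xi]^a,\qquad y_0\in V.$$
The value at $(x,y)$ is $b^a(x)\sum_\xi\chi\big(a(D_x(\xi)+h(\xi)+\xi\cdot(y-y_0))\big)$. Complete the square. The Gauss sum vanishes except for $q^{2d}c_x^2$ values of $y$. At those values it equals $c_x^{-1}q^{-d}|V|\chi(a\psi)$, with $\psi\in F$ independent of $a$. ∎

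Suitable forms are easy to give. For a basis $(b_j)$ on $\Omega$, take variables $u_x,w_x$, $x\in\Omega$, and choose $\delta$ with $u^2+uw+\delta w^2$ anisotropic. Let $\delta_{xj}=\delta$ if $b_j$ has a negative coefficient at $x$, and $\delta_{xj}=0$ otherwise. Put
$$D_x=u_x^2,\qquad h_j=\sum_{x\in\Omega}(u_xw_x+\delta_{xj}w_x^2).\tag{1}$$
Then $D_x+h_j$ is nondegenerate, and it is elliptic exactly when $\delta_{xj}\ne0$.

**Corollary II.2.** For every large $E$, there is a plain basis on $E$ whose vectors have a common norm in $\mathcal N$. Hence $\mathbb C^\Omega\otimes T_\xi\otimes\mathbb C^E$ is tiled for all $\Omega$ and $\xi\neq 0$.

*Proof.* Apply Lemma II.1 and (1) to the columns of a $W(n,k)$, with $n$ a power of $q$, and take disjoint copies. ∎

The next proof follows the method of signed designs [8], [15]. Hypergraphs may have repeated edges. A hypergraph is *resolvable* if it is a sum of partitions of its point set.

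**Lemma II.3.** Let $\mathcal H_0$ and $\mathcal H\neq\emptyset$ be regular $w$-uniform hypergraphs on $mw$ points, $m\geq3$. For all large $n$, there are permutations $\pi_i$ such that $\mathcal H_0+\pi_1\mathcal H+\dots+\pi_n\mathcal H$ is resolvable.

*Proof.* Work in the free abelian group on $w$-sets, modulo the partitions into $w$-sets. If $B\sqcup C=B'\sqcup C'$, then $[B]+[C]=[B']+[C']$. So $[S\cup x]-[S\cup y]$ takes the same value on disjoint $(w-1)$-sets $S$ avoiding $x,y$. Since $m\ge3$, it is independent of $S$. Therefore $[B]=\lambda+\sum_{x\in B}\lambda_x$ for suitable elements $\lambda,\lambda_x$. It follows that every regular hypergraph is an integer combination of partitions.

By symmetry, some $n_0$ permuted copies of $\mathcal H$ add up to a positive multiple of the sum of all partitions. Adding this sum often enough to $\mathcal H_0+j\mathcal H$, $0\le j<n_0$, makes all coefficients nonnegative. ∎

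**Proposition II.4.** Suppose that $|\Omega|\in\mathcal N$ and that $\mathbb C_0^\Omega\otimes\mathbb C^E$ is tiled. Then an $\mathrm{AD}(q,|\Omega|q^t)$ exists for all large $t$.

*Proof.* Enlarge $E$ and merge copies of tiles. We may then assume that all tiles have the same size $n$. By Corollary II.2, we may also assume that $\Omega\times E$ has a plain basis of norm $w=qn$, and that $m=|\Omega||E|/w\ge q$. Both families of supports are regular hypergraphs, because the corresponding projections have constant diagonal. Call them $\mathcal H_0$ and $\mathcal H$.

For any large $Z$, write
$$\mathbb C_0^{\Omega\times E\times Z}=(\mathbf 1\otimes\mathbb C_0^E\otimes\mathbf 1)\oplus(\mathbb C_0^\Omega\otimes\mathbb C^E\otimes\mathbf 1)\oplus\bigoplus_{F\xi}(\mathbb C^{\Omega\times E}\otimes T_\xi).$$
The first summand consists of tiles of full support. Tile each $\mathbb C^{\Omega\times E}\otimes T_\xi$ with a permuted copy of the plain basis, choosing the permutations by Lemma II.3. The tiles outside the first summand now fall into classes of $m$ tiles whose supports partition the points. Merge each class. ∎

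## III. Stable subspaces

A subspace $Y\subset\mathbb C^\Omega$ is *stable* if
$$\big(Y\otimes\mathbf 1_Z\ \oplus\ \mathbb C^\Omega\otimes\mathbb C_0^Z\big)\otimes\mathbb C^E$$
is tiled for some $Z$ and $E$. In this section, we prove that $\langle b\rangle$ is stable whenever $|b|^2\in\mathcal N$.

**Lemma III.1.**

(i) If $Y\otimes\mathbb C^E$ or $Y\otimes\mathbf 1_V\oplus\mathbb C^\Omega\otimes\mathbb C_0^V$ is stable, then so is $Y$.

(ii) A tile is stable if its size lies in $\mathcal N$ or is a power of $p$. Orthogonal sums of stable subspaces are stable.

(iii) If $\Omega\subset\Omega'$, then $Y\subset\mathbb C^\Omega$ is stable in $\mathbb C^\Omega$ if and only if it is stable in $\mathbb C^{\Omega'}$.

(iv) $Y$ is stable if and only if $Y\otimes\mathbf 1_V$ is stable.

(v) If $\big(\langle b\rangle\otimes\mathbf 1_V\oplus\mathbb C^\Omega\otimes\mathbb C_0^F\otimes\mathbb C_0^V\big)\otimes\mathbb C^E$ is stable, then so is $\langle b\rangle$.

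*Proof.* Part (i) follows from the definition. The first claim of (ii) follows from Corollary II.2. For the second, let $Y_i$ be stable by means of $Z_i$, and take $Z=\bigoplus Z_i$ and $E$ large. The lines of $Z_i$ are used for $Y_i$, and the other lines of $Z$ are covered by Corollary II.2.

The same corollary gives the forward implications in (iii) and (iv). For the converse in (iii), choose $E$ with $|\Omega||E|\ge|\Omega'|$. Each of the $|E|$ copies of $Y$ in $\mathbb C^{\Omega\times E}$ is stable by the forward implication, so (ii) and (i) apply.

For the converse in (iv), add $\mathbb C^\Omega\otimes\mathbb C_0^V$. For (v), add $\mathbb C^\Omega\otimes\mathbf 1_F\otimes\mathbb C_0^V\otimes\mathbb C^E$. Both are sums of tiles of $p$-power size, so (ii) and (i) apply again. ∎

**Lemma III.2.** Let $c$ have entries in $\{0,\pm1,\pm q^J\}$, where $J\ge0$ and $|c|^2/q^{2J}\in\mathcal N$. Then $\langle c\rangle$ is stable.

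*Proof.* We first complete $c$ to a basis. Discard the zero entries. If $J>0$, call a point *heavy* when $|c_x|=q^J$. Divide the other points into groups of size $q^{2J}$. The restrictions of $c$ to the heavy points and to the groups are $N=|c|^2/q^{2J}$ vectors of norm $q^{2J}$ with disjoint supports.

Adjoin vectors $q^Je_x$ on new heavy points until the number of vectors is the order of a $W(n,N)$. Normalize this matrix so that its first column combines the vectors into $c$. Its columns then give $n$ orthogonal vectors. On each group, add the $q^{2J}-1$ twisted vectors obtained by giving the restriction of $c$ a nonzero linear function on $F^{2J}$ as its phases. We get a basis $b_1=c,b_2,\dots$ on a set $\Omega$. Its nonzero coefficients are $\pm q^J$ at heavy points and $\pm1$ elsewhere. Each norm is $|c|^2$ or $q^{2J}$.

Let $V$ have the coordinates $u_x,w_x$ of (1) and further coordinates $s_i,s_i'$, $1\le i\le J$. For heavy $x$, add $\sum s_is'_i$ to $D_x$. Identify $V$ with a field $\mathbb F_Q$, with trace $\operatorname{Tr}$ to $F$.

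Let $\eta\in E$ have coordinates $U_x,W_x,S_i'\in\mathbb F_Q$ and $S_i\in F$. Define $D'_x(\xi,\eta)=\operatorname{Tr}(\xi U_x^2)$, and add $\sum S_i\operatorname{Tr}(\xi S'_i)$ when $x$ is heavy. Put $\Theta=D+D'$. Since $\Theta(0,\eta)=0$, the space in Lemma III.1(v) is the sum of the spaces
$$\langle(b_j+\Theta(\xi,\eta))[(\xi,\eta)]\rangle\qquad\text{with } j=1\text{ or }\xi\ne0.$$

For $j=1$, fix $\eta$ and sum over $\xi$. As $D'$ is linear in $\xi$, Lemma II.1 applies with the form $h_1$.

For $j>1$, fix $\xi\ne0$ and sum over $\eta$. Let $h_j'(U,W)$ be the form in (1) over $\mathbb F_Q$. Lemma II.1 applies with the form $\operatorname{Tr}(\xi h'_j)$, because taking traces preserves the type of a quadratic form.

All the resulting tiles are stable by Lemma III.1(ii). ∎

The next construction uses lines with distinct directions, as in Dillon's partial spreads [4], but the lines need not be concurrent.

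**Proposition III.3.** If $|b|^2\in\mathcal N$, then $\langle b\rangle$ is stable.

*Proof.* We may assume that $b=c$ has zero phases. Put $N=|c|^2$ and fix $J$ with $q^J\ge\max|c_x|$. Let $V=\mathbb F_Q^2$, where $Q\geq q^J$ is a large power of $q$. To each $x\in\Omega$ we assign signed affine lines of $V$.

- If $|c_x|\in\{0,1,q^J\}$, take $|c_x|$ concurrent lines with the sign of $c_x$.
- Otherwise, take $|c_x|+1$ such lines, and one line of the opposite sign that misses their common point.

Choose all these lines with distinct directions. Their number is congruent to $N$ modulo $2$.

We add points with $c_x=0$ until each of the $Q+1$ directions is used by exactly $N$ points. If $QN$ is odd, first add one point with $q$ concurrent positive lines in unused directions, and give these lines the $q$ distinct phases. All other lines have phase $0$. The number of missing lines is now even. Supply them in pairs, each pair consisting of two nonparallel lines of opposite signs on a new point. Finally, add points without lines until $|\Omega|$ is a multiple of the order of a $W(n,N)$.

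Let $f^a(x,y)$ be the sum of $\pm\chi(a\cdot\text{phase})$ over the lines of $x$ through $y$. This defines a twisted vector $f$ on $\Omega\times V$. Its coefficients are $0$ or $\pm1$, except at the common points of the pencils. There the absolute value is $q^J$ if $|c_x|=q^J$, and $|c_x|+1$ if $1<|c_x|<q^J$.

Expanding the indicator functions of the lines in characters gives
$$f^a=Q^{-1}\sum_{\xi\in V}u_\xi[\xi]^a .$$
Here $u_0=c$. For $\xi\ne0$, the twisted vector $u_\xi$ has exactly $N$ nonzero coefficients, all equal to $\pm1$. All the $u_\xi$ have norm $N$. Hence the $V$-translates of $f$ are orthogonal and have norm $NQ^2$, and their spaces add up to $\bigoplus_\xi\langle u_\xi[\xi]\rangle$.

For $\xi\ne0$, the vector $u_\xi$ is a column of a direct sum of copies of $W(n,N)$, after rows are permuted and their signs and phases changed. The other columns give stable spaces, by Lemma III.2 with $J=0$. By Lemma III.1, $\langle c\rangle$ is therefore stable if $\langle f\rangle$ is.

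Repeat the construction with the same $J$. After finitely many steps, and at least one, Lemma III.2 applies. ∎

## IV. Separated simplices

Put $\Lambda=\mathbb Z[1/p]$. A *simplex of ratio* $N$ is a linear map $\psi$ from $A$ into a coordinate space, with $\psi(z)\cdot\psi(z')=N\,z\cdot z'$. We write $[\psi]$ for its complex span.

We use the following facts from [10, §§55, 91–93, 101–104]. The spinor norm $\theta$ sends the reflection in $x$ to $x\cdot x/2$ modulo squares. The group $O'$ consists of the isometries with determinant $1$ and trivial spinor norm. Let $U$ be a positive definite rational space of dimension at least $5$.

- **(F1)** Let $M$ be a lattice on $U$. For the primes $\ell\ne p$, let $\sigma_\ell\in O'(U_\ell)$, with $\sigma_\ell\in O(M_\ell)$ for almost all $\ell$. Then there is $\sigma\in O'(U)$ with $\sigma_\ell^{-1}\sigma\in O(M_\ell)$ for all $\ell\neq p$. These elements can be made arbitrarily close to $1$ at finitely many primes. This is the strong approximation theorem.
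- **(F2)** Two unimodular $\Lambda$-lattices on $U$ are isometric, provided that both are odd at $2$ when $p\ne2$.
- **(F3)** The spinor norms of $SO(U)$ are all the positive rationals.
- **(F4)** For odd $\ell$, all maximal integral lattices on a quadratic space over $\mathbb Q_\ell$ are isometric. The isometries of a unimodular $\mathbb Z_\ell$-lattice of rank at least $2$ have unit spinor norm, and realize every pair consisting of a determinant $\pm1$ and a unit class.

**Lemma IV.1.** Let $\psi:A\to\mathbb Z^\Omega$ be a simplex of ratio $N\in\mathcal N$ that vanishes at some point $x$. Let $|\Omega|\ge q+8$ be a multiple of $4$. Then $[\psi]^\perp$ has an orthogonal basis of integer vectors with norms in $\mathcal N$.

*Proof.* Let $B$ be the dot product divided by $k$. By the four squares theorem, $B$ is rationally equivalent to the dot product. The lattice $\Lambda\psi(A)+k\Lambda^\Omega$ is $B$-integral, and it is unimodular at the primes not dividing $kp$. By (F4), it lies in a unimodular $\Lambda$-lattice $L$. Taking duals in $k\Lambda^\Omega\subset L$ gives $L\subset\Lambda^\Omega$.

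The sublattice $\Lambda\psi(A)$ is unimodular, so it splits off. Its complement $L'$ is unimodular and contains $ke_x$, of odd norm $k$.

Put $N/k=p^u$. Over $\mathbb Q$ we have $p^uA\perp\langle p^uq\rangle\cong p^uI_q$ and $p^uI_4\cong I_4$, where the factors scale the forms. By Witt cancellation, $L'\otimes\mathbb Q$ has a diagonal form whose entries are powers of $p$. By (F2), so does $L'$. Clear denominators by powers of $p$. ∎

A simplex $\psi:A\to\Lambda^\Omega$ is *separated* if there are integer vectors $s_g$, $g\in F$, with disjoint supports and the following two properties.

- $\psi(z)\equiv\sum z_gs_g\pmod\nu$ for all $z\in A$.
- For each $c\ne0$, the number of entries of $s_g$ equal to $c$ is, modulo $\nu$, independent of $g$.

**Proposition IV.2.** Let $\psi$ be a separated simplex of ratio $N\in\mathcal N$ that is orthogonal to $\mathbf 1$. Then $[\psi]$ is stable.

*Proof.* We construct a simplex on a larger set whose vertices have disjoint supports and whose translates are orthogonal.

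*Step 1: vertices.* Put $a_g^0=\psi(e_g-q^{-1}\mathbf 1)$ and $s=\sum s_g$. Then $a_g^0\equiv s_g-s$ and $s\cdot a^0_g\equiv0$ modulo $\nu$. Choose $k'$ with $kk'\equiv1\pmod\nu$, and put
$$a_g=a_g^0+kk'\Big(s-N^{-1}\sum_h(s\cdot a_h^0)a_h^0\Big).$$
The added vector is orthogonal to $[\psi]$. Hence $a_g\equiv s_g\pmod\nu$, $\psi(z)=\sum z_ga_g$, and $a_g\cdot a_h=N\delta_{gh}+\beta$ for some $\beta$. All the $a_g$ have the same coordinate sum. After scaling by a power of $q$, they are integer vectors.

*Step 2: disjoint supports.* Let $V=F^d$, with $d\to\infty$. For a projective point $P$, let $1_P$ be the indicator function of its $\nu$ nonzero vectors. Let $\delta_0$ be the indicator function of the origin.

We use integer combinations $f$ of these functions. Their transforms $\hat f(\xi)=\sum_yf(y)\chi(\xi\cdot y)$ are integer valued and constant on projective points.

Put $\lambda=q^{d-d_0}$, with $d_0$ large and fixed, and put $b_{xg}=(\lambda a_g(x)-s_g(x))/\nu$. For each $x$, choose at random disjoint sets $\mathcal P_{xg}$, $g\in F$, of $|b_{xg}|$ projective points. Define
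$$f_{xg}=s_g(x)\delta_0+\operatorname{sgn}(b_{xg})\sum_{P\in\mathcal P_{xg}}1_P .$$
Then $\hat f_{xg}(0)=\lambda a_g(x)$. For $\xi\ne0$, the values $\hat 1_P(\xi)\in\{\nu,-1\}$ have sum $-1$ over all $P$. By Hoeffding's inequality for sampling without replacement [9], some choice gives $\hat f_{xg}(\xi)=O(\sqrt{dq^d})$ for all $x$, $g$ and $\xi\neq0$.

Replace each $x$ by $q$ copies, and put
$$\Gamma_{gh}=\sum_x\hat f_{xg}\hat f_{xh},\qquad N'=q\lambda^2N\asymp q^{2d}.$$
Then $\Gamma_{gh}(0)=N'\delta_{gh}+q\lambda^2\beta$, and $\Gamma_{gh}(\xi)=O(dq^d)$ for $\xi\neq0$.

We now add further points $x$. At each of them, the functions $f_{xg}$ have disjoint supports and sum zero. Functions that are not mentioned are zero.

*Step 3: cross terms.* For $g\ne h$, the function $\Gamma_{gh}-\Gamma_{01}$ is the transform of
$$R=\sum_x(f_{xg}*f_{xh}-f_{x0}*f_{x1}).$$
This function is divisible by $q$, vanishes at $0$, and has sum zero. By Parseval's identity, $\|R\|_1\le\|\Gamma_{gh}-\Gamma_{01}\|_2=o(q^{2d})$. So $R$ is a sum of $o(q^{2d})$ terms $q(1_P-1_{P'})$.

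For each term, choose a third point $P''$ on the projective line $PP'$. Add a point $x$ with
$$f_{xg}=\nu\delta_0-1_{P''},\qquad f_{xh}=1_{P'}-1_P.$$
The convolution of these functions is $q(1_{P'}-1_P)$. After doing this for each unordered pair $\{g,h\}$, all the $\Gamma_{gh}$ with $g\ne h$ equal one function $\rho$.

*Step 4: multiplicities.* Let $f_g$ be the vector $(x,y)\mapsto f_{xg}(y)$, and let $c\notin\{0,-1,\nu\}$. The numbers of entries $c$ in the various $f_g$ are congruent modulo $\nu$. They are $o(q^{2d})$, and only boundedly many values $c$ occur.

We can add $\nu$ entries $c$ to $f_g$ by using one new point. Its function is $c1_P$ plus $O(1)$ terms of the form $-1_{P'}$ or $\nu1_{P'}$, on distinct projective points, chosen to make the sum zero. In this way, make the multiplicity of every such $c$ independent of $g$.

Steps 3 and 4 add $o(q^{2d})$ points, each with bounded transforms. So $\rho(\xi)$ and $\Gamma_{gg}(\xi)$ are still $o(q^{2d})$ for $\xi\ne0$.

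*Step 5: norms.* For large $d$ and $\xi\neq0$, the integer $\Delta_g(\xi)=N'+\rho(\xi)-\Gamma_{gg}(\xi)$ is positive. Replace every point by $q^{2d}$ copies. Then, for each $g$ and each line $F\xi$, add $\Delta_g(\xi)$ points with $f_{xg}=q\mathbf 1_{\xi^\perp}-1$. This function takes the values $\nu$ and $-1$. Its transform is $q^d$ on $F^*\xi$ and zero elsewhere.

Add unused points so that the new point set $\Omega'$ satisfies the conditions of Lemma IV.1. With $N''=q^{2d}N'$, we now have
$$\Gamma_{gh}(\xi)=N''\delta_{gh}+q^{2d}\rho(\xi)\qquad\text{for all }\xi\in V.\tag{2}$$

*Step 6: conclusion.* By (2), the $V$-translates of the simplex $z\mapsto\sum z_gf_g$ are mutually orthogonal. Since the $f_g$ have disjoint supports, (2) also gives $|f_g|^2=N''$.

The $f_g$ have equal sums and equal norms. Together with Step 4, this forces the multiplicities of $\nu$ and of $-1$ to be independent of $g$ as well. Thus, after relabelling points, each translate spans a space $\langle c\rangle$ with $|c|^2=N''\in\mathcal N$. It is stable by Proposition III.3.

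By (2), each map $\psi_\xi(z)=\big(\sum_gz_g\hat f_{xg}(\xi)\big)_x$ is an integral simplex of ratio $N''$. The translates together span
$$[\psi_0]\otimes\mathbf 1_V\oplus\bigoplus_{F\xi}[\psi_\xi]\otimes T_\xi .$$
Each $[\psi_\xi]^\perp\otimes T_\xi$ is stable, by Lemma IV.1, Proposition III.3 and Lemma III.1. Hence $[\psi_0]\otimes\mathbf 1_V\oplus\mathbb C^{\Omega'}\otimes\mathbb C_0^V$ is stable, and so is $[\psi_0]$.

Finally, $\psi_0$ is a multiple of $\psi$, repeated $q^{2d+1}$ times and extended by zeros. Apply Lemma III.1(iii) and (iv). ∎

## V. Frames of separated simplices

Let $K=1+\nu r$ and $M=A^r$. A *frame of ratio* $n$ consists of $r$ mutually orthogonal simplices of ratio $n$ in the zero-sum space on $K$ points. We view it as a linear map on $M$. Two frames of the same ratio over a field differ by an isometry of the space of $M$.

For a prime $\ell\mid\nu$, let $\nu_\ell$ be the $\ell$-part of $\nu$. A frame over $\mathbb Z_\ell$ is *separated* if its simplices satisfy the definition of Section IV, with the congruence for $\psi$ taken modulo $\nu_\ell$. The multiplicities are still counted modulo $\nu$.

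In this section, we construct separated frames locally and then approximate them by a frame over $\Lambda$. Here $J$ denotes an all-one matrix.

Take the point set $\{\infty\}\cup([r]\times F^*)$. For an $r\times r$ matrix $X=I-\nu C$, put
$$a_{i\gamma}=e_{(i,\gamma)}\quad(\gamma\in F^*),\qquad a_{i0}=(X\mathbf 1)_ie_\infty+\sum_{j,\gamma}C_{ij}e_{(j,\gamma)},\qquad\psi_X(z)=\sum z_{ig}a_{ig}.$$
All these vertices have coordinate sum $1$. Moreover,
$$(a_{i\gamma}-a_{i0})\cdot(a_{j\gamma'}-a_{j0})=\delta_{ij}(1+\delta_{\gamma\gamma'})+\Phi_{ij},$$
where $\Phi=(X\mathbf 1)(X\mathbf 1)^T+\nu CC^T-C-C^T-I$. Hence $\psi_X$ is a frame of ratio $1$ when $\Phi=0$, that is, when
$$X(I+\nu J)X^T=qI.\tag{3}$$
This frame is separated at $\ell$ if $C$ is integral and all $C_{ii}\equiv0\pmod{\nu_\ell}$.

Put $d_i=e_{i0}-\nu^{-1}\sum_{\gamma\neq0}e_{i\gamma}$. The vector $\psi_X(d_i)$ is linear in the $i$th row of $X$, and $\psi_X$ is independent of $X$ on the complement of the $d_i$. So replacing $X$ by $\sigma X$, with $\sigma\in O_r$, changes the frame by an isometry of the span of the $d_i$. For $\sigma\in SO_r$, this isometry has spinor norm $\theta(\sigma)$. For the reflection in $x$, it has spinor norm $2q\nu|x|^2$.

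**Lemma V.1.** Let $\ell\mid\nu$, and assume that $4\mid r$ if $\ell=2$. Then (3) has a solution over $\mathbb Z_\ell$ in which $C$ is congruent modulo $\nu_\ell$ to the adjacency matrix of a tournament.

*Proof.* Start with a tournament matrix $C$, with vector of out-degrees $\delta$. If $\ell=2$, make all degrees even by ordering blocks of four vertices transitively, with degrees $0,2,2,2$ inside each block. Then
$$\Phi(C)=\nu\big(CC^T-\delta\mathbf 1^T-\mathbf 1\delta^T+\nu\delta\delta^T\big).$$
So $\Phi(C)=\mu(D+D^T)$, with $\mu=\nu$ and $D$ integral at $\ell$. Whenever this holds with $\nu\mid\mu$, expansion gives $\Phi(C+\mu D)=\nu\mu(D'+D'^T)$ with $D'$ integral. Iterate. ∎

We call the resulting frame, multiplied by any unit of $\mathbb Z_\ell$, a *tournament frame*. Modulo $\nu_\ell$, its vertices are that unit times $0/1$ vectors whose weights are $1$ modulo $\nu$. For a frame $\psi$, write $\psi^E$ for the sum of $|E|$ copies on disjoint point sets.

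**Lemma V.2.** Let $\ell\mid\nu$ be odd, let $\psi$ be a tournament frame, and let $E$ be large. There is $\sigma\in O(M_\ell^E)$, with any prescribed determinant and unit spinor norm, such that $\psi^E\sigma$ is separated.

*Proof.* Isometries modulo $\nu_\ell$ lift to $\mathbb Z_\ell$, and their determinants and spinor norms can be read modulo $\ell$. So we work over $S=\mathbb Z/\nu_\ell$.

Let $G$ be the additive group of $F$, written multiplicatively, acting on $A$ by translation. Then $A\otimes S$ is free of rank one over $R=S[G]/(\sum_{g\in G} g)$. This ring has the involution $\bar g=g^{-1}$. Unitary matrices over $R$ act isometrically on copies of the first simplex. If all entries of the matrix have the form $sg$, with $s\in S$ and $g\in G$, the new simplices are separated.

If $q$ is even, then $\nu$ is odd and $\det A=q\equiv 1$. So the matrices in $O_2(S)$ already give all determinants and spinor norms.

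Let $q$ be odd. Transposing two labels in one simplex gives determinant $-1$. It remains to find a unitary matrix with entries $sg$, acting with determinant $1$ and nonsquare spinor norm. Since $\nu$ is even, orthogonal matrices over $S$ act as elements of $O'$.

The norm $R^*\to S^*$ is onto, so choose $a$ with nonsquare norm, and put $c=a/\bar a$. Multiplication by $c$ is the product of the involutions $x\mapsto\bar x$ and $x\mapsto c\bar x$. Their $(-1)$-eigenspaces are $R^-=\{x:\bar x=-x\}$ and $aR^-$. The determinants of these two spaces differ by the norm of $a$. Hence $c$ acts with determinant $1$, and $\theta(c)$ is a nonsquare.

Lift $c$ to $\sum c_gg\in S[G]$ with $\sum c_g=1$. Put $P=(c_{g/h}\,g/h)_{g,h\in G}$. This matrix is conjugate by $\operatorname{diag}(g)$ to the orthogonal matrix $(c_{g/h})$, so it acts as an element of $O'$. It multiplies constant vectors by $c$. Therefore its restriction to the zero-sum vectors has spinor norm $\theta(c)$.

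Let $w=\nu_\ell+1$, an even number. Choose $W\in O_{w+1}(S)$ with first row $(1,\dots,1,0)$. Split $(R^G)^{\otimes w}$ into the following parts: the constants $U_0$; the spaces $U_j$, $1\le j\le w$, of tensors that have sum zero in factor $j$ and are constant in the others; and the orthogonal complement $U_*$. Define a unitary map of $R^{w+1}\otimes(R^G)^{\otimes w}$ as follows.

- On $R^{w+1}\otimes U_0$, use $\operatorname{diag}(c,1,\dots,1)W$.
- On $R^{w+1}\otimes U_j$, use the permutation matrix of $(1\;j)$, with its $(1,j)$ entry replaced by $P$ acting on factor $j$.
- On $R^{w+1}\otimes U_*$, use the permutation matrix of $(1\;\,w+1)$.

For $j\le w$, the $(1,j)$ block of this map is $P$ on factor $j$, tensored with averaging on the other factors. All other blocks have entries in $S$. Thus all entries have the form $sg$. The determinant is $1$, and the spinor norm is $\theta(c)^{1+w}=\theta(c)$. ∎

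**Proposition V.3.** Let $v_0\in\mathcal N$ be admissible. For some $K=v_0q^t$, there is a rational frame $\psi^0$ with ratio in $\mathcal N$ and the following properties.

(i) For each odd $\ell\ne p$, there is an integral frame $\psi^0\sigma_\ell$ over $\mathbb Z_\ell$ such that $\theta(\sigma_\ell)$ has even valuation. For $\ell\mid\nu$, it is a tournament frame.

(ii) If $p$ is odd, there is a separated frame $\psi^0\sigma_2$ over $\mathbb Z_2$ with $\sigma_2\in O'$.

*Proof.* Suppose first that $q$ is even. By [12], we can choose $K$ to be the order of a normalized Hadamard matrix. Index its nonconstant columns as $h_{ia}$, with $i\in[r]$ and $a\in F^*$. Put
$$\psi^0(z)=q^{-1}\sum_{i,a,g}z_{ig}\chi(ag)h_{ia}.$$
This is a frame over $\Lambda$ of ratio $K/q\equiv1\pmod\nu$. For $\ell\mid\nu$, there is a tournament frame of this ratio. Both frames map $M_\ell$ onto the same unimodular lattice, so (i) follows from (F4).

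Now let $q$ be odd. Replacing $K$ by $qK$ preserves admissibility and replaces $r$ by $qr+1$. If $q\equiv1\pmod4$, this map is transitive modulo every power of $2$, so we may make $r$ divisible by as high a power of $2$ as we wish. If $q\equiv3\pmod 4$, we may make $r$ even. In both cases $K$ is then a square, and hence $4\mid r$. We take $r$ large.

Write $K=m^2$, choosing the sign so that $m\equiv1\pmod4$. Put
$$Y_\pm=I+\frac{\nu}{1\pm m}J,\qquad d=\frac{m(m+1)}2>0.$$
Then $Y_\pm^2=I+\nu J$, and $Y_-=\tau Y_+$, where $\tau$ is the reflection in $\mathbf 1$.

Let $\alpha$ be a direct sum of copies of an integral $4\times4$ quaternion matrix of norm $q$. Thus $\alpha\alpha^T=qI$ and $\det\alpha=q^{r/2}$. By (F3), choose $\sigma_0\in SO_r(\mathbb Q)$ with spinor norm $d$. Then $X_0=\sigma_0\alpha Y_+^{-1}$ solves (3). Put $\psi^0=m\psi_{X_0}$, a frame of ratio $K$.

*Odd primes $\ell\ne p$.* We find $X$ with $m\psi_X$ integral and compare it with $X_0$.

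Suppose that $\ell\nmid\nu(m+1)$. Let $\sigma$ act as $\operatorname{diag}(m,m^{-1})$ on a hyperbolic plane of $\mathbb Z_\ell^r$ orthogonal to $\mathbf 1$, and trivially on its complement. Take $X=\alpha\sigma Y_+^{-1}$. Then $mX=\alpha(m\sigma-\nu J/(m+1))$ is integral. The relative spinor norm is $md$, which has even valuation.

In all other cases, let $Y=Y_-$ if $\ell\mid m+1$, and $Y=Y_+$ otherwise. Both $Y$ and $Y^{-1}$ are integral. If $\ell\nmid\nu$, take $X=\alpha Y^{-1}$. If $\ell\mid\nu$, take $X$ from Lemma V.1; then $XY\equiv I\pmod\ell$. In both cases $XY\alpha^{-1}\in SO_r(\mathbb Z_\ell)$.

If $Y=Y_+$, then $d$ is a unit. If $Y=Y_-$, the reflection $\tau$ contributes $\nu r=m^2-1$, up to units and squares, and this has the same valuation as $d$. This proves (i).

*The prime $2$, for $q\equiv3\pmod4$.* Take a tournament frame of ratio $m^2$. Transposing two labels corrects the determinant. Replacing $d$ by $2d$ corrects the parity of the valuation of the spinor norm, and does not affect (i).

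The even unimodular lattice $M_2$ splits off a hyperbolic plane. On that plane, $\operatorname{diag}(u,u^{-1})$ has any prescribed unit spinor norm $u$, and it is the identity modulo $\nu_2=2$. This proves (ii) in this case.

*The prime $2$, for $q\equiv1\pmod4$.* Here $r$ is as close to $0$ in $\mathbb Z_2$ as we wish, so $m$ is close to $1$. In particular, $d$ is a square in $\mathbb Z_2$.

Use blocks of order $r'=r/2$, and write $\alpha=\alpha'\oplus\alpha'$. Let $X'$ be a solution of order $r'$ from Lemma V.1. Put $Y'=I+\nu J/(1+m')$, where $m'=\sqrt{1+\nu r'}$ is close to $1$. Then $\beta=X'Y'$ satisfies $\beta\beta^T=qI$. Define
$$T=\frac\nu4\begin{pmatrix}0&J\\-J&0\end{pmatrix},\qquad\varrho=(I+T)(I-T)^{-1},\qquad X=(\beta\oplus\beta)\varrho Y_+^{-1}.$$
Then $X$ solves (3). Since $J^2=r'J$ is close to $0$,
$$X\equiv\begin{pmatrix}X'&0\\-\nu X'J&X'\end{pmatrix}\pmod{\nu_2^2}.$$
Hence $m\psi_X$ is separated.

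The map $\varrho$ is a plane rotation with spinor norm $1+(\nu r'/4)^2$, which is a square. The isometry $X(\alpha Y_+^{-1})^{-1}$ is a conjugate of $\varrho$ by a similarity, multiplied by $\beta\alpha'^{-1}\oplus\beta\alpha'^{-1}$. Both factors lie in $O'$, and so does $\sigma_0$. This proves (ii). ∎

**Corollary V.4.** For this $K$, the space $\mathbb C_0^K$ is stable.

*Proof.* Let $E=E_1\times E_2$ be large. For each $\ell\ne p$, take $|E|$ copies of the local frame of Proposition V.3.

Choose distinct elements $\eta_\ell\in E_2$ for the primes $\ell\mid\nu$, with $\eta_2=0$ if $2\mid\nu$. At $\ell$, reindex the copies so that the simplex with index $(i,\eta',\eta'')$ is supported over $\eta''+\eta_\ell\in E_2$.

At each odd $\ell\neq p$, correct the determinant and the unit spinor norm. Use (F4) if $\ell\nmid\nu$. If $\ell\mid\nu$, use Lemma V.2 on the $E_1$-copies over one element of $E_2$. All the local frames now differ from $(\psi^0)^E$ by elements of $O'$. For almost all $\ell$, these elements preserve $M_\ell^E$.

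By (F1), there is a frame over $\Lambda$ for $\mathbb C_0^K\otimes\mathbb C^E$ that agrees with the local frame modulo $\nu_\ell$ for every $\ell\mid\nu$. For a fixed simplex, the vectors $s_g$ at different primes lie over different elements of $E_2$. Combining them by the Chinese remainder theorem shows that the simplex is separated modulo $\nu$. Apply Proposition IV.2 and Lemma III.1(i) and (ii). ∎

## VI. Existence of the designs and codes

*Proof of Theorem I.3.* Necessity is Proposition I.2. Let $v_0=kp^a$ be admissible. By Corollary V.4, $\mathbb C_0^K$ is stable for some $K=v_0q^t$. This means that $\mathbb C_0^{K|Z|}\otimes\mathbb C^E$ is tiled for some $Z$ and $E$. By Proposition II.4, an $\mathrm{AD}(q,v_0q^j)$ exists for all large $j$. Apply this to one admissible exponent $a$ in each residue class modulo $e$ that contains one. ∎

Lemma I.1 and the standard correspondences [1], [11] give the following restatement.

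**Corollary VI.1.** Fix $q=p^e>2$ and $k$ prime to $p$. For large $t$ and $v=kp^t$, each of the following exists if and only if $v$ is admissible:

(i) a homogeneous GH code of length $v$ over $\mathbb F_q$;

(ii) an orthogonal array of strength $2$ with $v$ runs, $q$ symbols and $(v-1)/(q-1)$ factors, which meets the Plackett–Burman bound.

**Example VI.2.** For $q=3$ and large $t$, an $\mathrm{AD}(3,k3^t)$ with $3\nmid k$ exists exactly when $k$ is an odd square. For $q=4$, odd $k$ and large $t$, an $\mathrm{AD}(4,k2^t)$ exists exactly when $k2^t\equiv1\pmod3$. For $q=13$, an $\mathrm{AD}(13,25\cdot13^t)$ exists for all large $t$.

## VII. Conclusions

We have shown that the classical necessary conditions for affine designs are asymptotically sufficient whenever the number $q>2$ of blocks in a parallel class is a prime power. With Seberry's theorem for $q=2$, this determines, for every prime power and every $k$, all but finitely many of the orders $kp^t$ that occur. The conjecture that only the classical parameters occur therefore fails for every $q>2$ and every admissible $k>1$.

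The proof gives no useful bound on $t_0$, and it does not treat values of $q$ that are not prime powers. Further research could address these two questions. Another direction is to determine which of the ranks and kernel dimensions studied in [5] are attained by homogeneous GH codes.
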